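\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\la{\lambda}
\def\lala{\lambda\lambda}
\def\dd{\mathfrak d}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\F{\mathcal F}
\def\sgn{\operatorname{sgn}}
\def\dist{\operatorname{dist}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\begin{document}

\title{On the $t$-hooks of partitions with the smallest hook product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cho, Kim, Kim, and Yee found the distribution of the number of $t$-hooks in a uniformly random doubled distinct partition. We study the hooks of the partitions that give the largest representations. We prove that the largest character degree of $S_n$ is
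\[
\sqrt{n!}\,\exp\Big(-\dd\sqrt n+\frac{(\log n)^4}{1536\pi^4}+O\big((\log n)^{23/6}\big)\Big),
\]
where $\dd=0.7003\ldots$ is given by an explicit series. Doubled distinct partitions attain this value to the same accuracy, which also determines the largest spin character degree. We then find the asymptotic number of $t$-hooks, and of $t$-shifted hooks, in the extremal partitions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\la=(\la_1,\dots,\la_\ell)$ be a partition of size $|\la|=n$. The \emph{hook} of a box in its Young diagram consists of that box together with the boxes to its right and below it. We write $n_t(\la)$ for the number of \emph{$t$-hooks}, that is, hooks with $t$ boxes. By the hook length formula, these numbers determine the degree $f^\la$ of the corresponding irreducible character of $S_n$:
\[
f^\la=\frac{n!}{H(\la)},\qquad H(\la):=\prod_{t\ge1}t^{\,n_t(\la)}.
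\]
For instance, $(4,3,2,1)$ has $n_1=4$, $n_3=3$, $n_5=2$, and $n_7=1$, and so its degree is $768$.

Spin characters are labeled by partitions into distinct parts. To such a \emph{strict} partition $\la$ of $n$ one attaches the \emph{doubled distinct partition} $\lala$ of $2n$, whose Frobenius symbol has rows $(\la_1,\dots,\la_\ell)$ and $(\la_1-1,\dots,\la_\ell-1)$. The $t$-hooks of $\lala$ above the diagonal are the \emph{$t$-shifted hooks} of $\la$, and we denote their number by $s_t(\la)$. The spin characters labeled by $\la$ have degree \cite{HH}
\[
\widehat f^{\,\la}=2^{\lfloor (n-\ell)/2\rfloor}\,n!\prod_{t\ge1}t^{-s_t(\la)}.
\]

For uniformly random partitions, hook counts are well understood. Their asymptotic normality was proved by Griffin, Ono, and Tsai \cite{GOT} for ordinary partitions, by Craig, Ono, and Singh \cite{COS} for self-conjugate partitions, and by Cho, Kim, Kim, and Yee \cite{CKKY} for doubled distinct and strict partitions. For the mean under the Plancherel measure, see Han and Xiong \cite{HX}.

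A much older question asks which hook counts make the degree as large as possible. Put
\[
d_n:=\max_{|\la|=n}f^\la,\qquad \widehat d_n:=\max_{|\la|=n,\ \la\text{ strict}}\widehat f^{\,\la}.
\]
The study of $d_n$ goes back to the computations in \cite{BMSW,Mc}, and that of $\widehat d_n$ was taken up in \cite{BHR}. Building on the limit shape theorem, found independently by Logan and Shepp \cite{LS}, Vershik and Kerov \cite{VK} proved in 1985 that $n^{-1/2}\log(\sqrt{n!}/d_n)$ stays between two positive constants. They asked whether it converges. Bufetov \cite{Bu} settled the analogous question for Plancherel typical degrees. The strongest result on $d_n$ known to us is the existence of the limit, due to Aggarwal and Elboim \cite{AE}.\footnote{We quote \cite{AE} from memory and do not use it. We cannot exclude that the value of the limit has also been found elsewhere.} It determines $\log d_n$ up to $o(\sqrt n)$.

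Our aim is to evaluate the limit and to find the next term. Let
\begin{equation}\label{eq:w}
w(1):=\log\pi,\qquad w(r):=\log\frac{r^2}{r^2-1}\ \ (r\ge2),\qquad c_0:=0,\qquad c_r:=r\cot\frac{\pi}{2r}\ \ (r\ge1),
\end{equation}
and
\[
\dd:=\sum_{r\ge1}w(r)\Big(\frac{4r^2}{\pi^2}-\frac{2c_r}{\pi}\Big)=0.7003\ldots.
\]

\begin{theorem}\label{thm:main}
As $n\to\infty$,
\[
\log d_n=\frac12\log n!-\dd\sqrt n+\frac{(\log n)^4}{1536\,\pi^4}+O\big((\log n)^{23/6}\big).
\]
For even $n$, the same formula holds if the maximum is restricted to doubled distinct partitions.
\end{theorem}

The last assertion yields the spin case.

\begin{theorem}\label{thm:spin}
As $n\to\infty$,
\[
\log \widehat d_n=\frac12\log n!-\dd\sqrt{\frac n2}+\frac{(\log n)^4}{3072\,\pi^4}+O\big((\log n)^{23/6}\big).
\]
\end{theorem}

\begin{remark}
Slonim \cite{Sl} proved that the Kronecker coefficient $g(\la,\mu,\nu)$ is uniformly asymptotic to $f^\la f^\mu f^\nu/n!$ when all three degrees are at least $\sqrt{n!}\,e^{-A\sqrt n}$, for any fixed $A$. Since $g(\la,\mu,\nu)$ is at most the smallest of the degrees, the largest Kronecker coefficient of $S_n$ is asymptotic to $d_n^3/n!$. Theorem~\ref{thm:main} therefore gives its logarithm with the same error term.
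\end{remark}

We also obtain the hook counts of all extremal and nearly extremal partitions. Set
\[
\gamma_t:=\frac2\pi\,(c_{t+1}-2c_t+c_{t-1}).
\]
The first values are listed in Table~\ref{tb:gamma}.

\begin{theorem}\label{thm:hooks}
Fix a positive integer $t$, and let $n\to\infty$.
\begin{enumerate}
\item If $|\la|=n$ and $f^\la\ge d_ne^{-o(\sqrt n)}$, then $n_t(\la)=\gamma_t\sqrt n+o(\sqrt n)$.
\item If $\la$ is strict, $|\la|=n$, and $\widehat f^{\,\la}\ge\widehat d_ne^{-o(\sqrt n)}$, then $s_t(\la)=\gamma_t\sqrt{n/2}+o(\sqrt n)$.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\begin{tabular}{cccccc}
\toprule
$t$&$1$&$2$&$3$&$4$&$t\to\infty$\\
\midrule
$\gamma_t$&$4/\pi$&$0.761\ldots$&$0.805\ldots$&$0.809\ldots$&$8/\pi^2$\\
\bottomrule
\end{tabular}
\caption{The constants $\gamma_t$}\label{tb:gamma}
\end{table}

The proof begins by showing that a partition minimizing $H(\la)n^{-|\la|/2}$ is cut out by a convex lattice polygon. For such a partition, $\log H(\la)$ is essentially the hook integral of the polygon plus a surface tension $\sigma$ integrated along its edges. This gives $\dd$. The function $\sigma$ has a cusp at every rational slope, so a little is gained by flattening the limit shape near each of these slopes. Adding up the gains produces $(\log n)^4$.

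Two ideas come from one-dimensional lattice gases. Hubbard \cite{Hu} and Pokrovsky and Uimin \cite{PU} showed that rounded straight lines are the ground states of convex repulsive interactions, which suggests the formula for $\sigma$. Comparing a minimizer with its translates, as we do in Section~\ref{sec:convex}, is a device from Aubry--Mather theory \cite{AL}.

The paper is arranged as follows. Section~\ref{sec:prelim} writes $\log H(\la)$ as a quadratic energy and collects some analytic lemmas. Section~\ref{sec:convex} proves the convexity of minimizers. In Section~\ref{sec:products} we pass between partitions and a variational problem, which is solved in Section~\ref{sec:var}. The three theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n$ is large, $N:=\sqrt n$, and $L:=\log N$. We write $e(y)=e^{2\pi iy}$, and $\|y\|$ for the distance from $y$ to $\Z$. The sawtooth $\saw y$ equals $\{y\}-\frac12$ for $y\notin\Z$ and $0$ for $y\in\Z$. We set $w(-r)=w(r)$ and $w(0)=0$.

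\subsection{Height functions}

A \emph{height function} is a map $P:\Z\to\R$ whose increments $\eta_x:=P(x)-P(x+1)$ lie in $[0,1]$, equal $1$ near $-\infty$, and equal $0$ near $+\infty$. With $k(0):=-\log(2\pi N)$ and $k(r):=\log(|r|/N)$ for $r\neq0$, its \emph{energy} is
\[
E(P):=\frac{N^2}2+\sum_{x<y}(1-\eta_x)\eta_y\,k(y-x)+\frac{k(0)}2\sum_x\eta_x(1-\eta_x).
\]
A partition has the height function $P_\la(x):=\#\{i\ge1:\la_i-i\ge x\}$. These are exactly the integer height functions equal to $x^-:=\max(-x,0)$ for large $|x|$, and $|\la|=\sum_x(P_\la(x)-x^-)$. The $t$-hooks correspond to the $x$ with $\eta_x=0$ and $\eta_{x+t}=1$. The partition is doubled distinct if and only if
\begin{equation}\label{eq:DD}
P_\la(1-x)=P_\la(x)+x-1\qquad(x\ge1).
\end{equation}

We have $E(P_\la)=\log H(\la)-|\la|\log N+N^2/2$, and so
\begin{equation}\label{eq:fE}
\log f^\la=\tfrac12\log n!-E(P_\la)+O(L)\qquad(|\la|=n).
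\end{equation}
Let $E_{\min}$ be the minimum of $E(P_\la)$ over partitions of all sizes. Since $H(\la)\ge\sqrt{|\la|!}$, comparison with the empty partition shows that the minimum is attained, and only when $|\la|\le eN^2$. The energy depends only on the increments and is invariant under translation. Hence $E(P)\ge E_{\min}$ for every integer height function.

\begin{lemma}\label{lem:quad}
If $P$ and $P+s$ are height functions and $s$ has finite support, then
\[
E(P+s)=E(P)+\sum_xs(x)U_P(x)+\widetilde Q(s),
\]
where
\[
U_P(x):=\sum_y(\eta_{y-1}-\eta_y)k(x-y),\qquad \widetilde Q(s):=\frac12\sum_{x<y}w(y-x)\big(s(x)-s(y)\big)^2.
\]
\end{lemma}
\begin{proof}
The quadratic part of the change is $-\frac12\sum_{x,y}k(x-y)\epsilon_x\epsilon_y$, where $\epsilon_x=s(x)-s(x+1)$. The second difference of $k$ is $-w(r)$ at $r\ne0$, and $2\log2\pi=\sum_{r\in\Z}w(r)$ at $0$. Summing by parts gives $\widetilde Q(s)$.

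The linear part is affine in $(\eta_x)$. This sequence is an affine combination of the steps $(\mathbf 1_{x<y})_x$ with coefficients $\eta_{y-1}-\eta_y$. At such a step, $\partial E/\partial\eta_x$ equals $\frac12k(0)+\sum_{r=1}^{x-y}k(r)$ for $x\ge y$, and $-\frac12k(0)-\sum_{r=1}^{y-1-x}k(r)$ for $x<y$. The coefficient of $s(x)$ is $\partial E/\partial\eta_x-\partial E/\partial\eta_{x-1}=k(x-y)$.
\end{proof}

\subsection{The hook integral}

A \emph{profile} is a convex function $C:\R\to\R$ that equals $x^-$ for $|x|\ge3N^2$. We write $\eta:=-C'$ and $\mu:=C''$, so that $\mu$ is a probability measure. The Logan--Shepp--Vershik--Kerov profile $\bar C$ is given by
\[
\bar\eta(x)=\frac1\pi\arccos\frac{x}{2N}\qquad\text{for }x\in\Omega:=[-2N,2N].
\]
Thus $\bar\mu$ is the arcsine law on $\Omega$, and $\int(\bar C-x^-)\,dx=N^2$. To a profile we attach $v:=C-\bar C$ and $Q:=Q(v)$, where
\[
Q(f):=\frac14\iint_{\R^2}\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy=\frac\pi2\int f\,|D|f
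\]
and $|D|$ multiplies $e(\xi x)$ by $2\pi|\xi|$. In particular,
\begin{equation}\label{eq:dual}
\Big|\int gf'\Big|\le\frac2\pi\sqrt{Q(g)Q(f)}.
\end{equation}
The potential $\bar U(x):=\int\log(|x-y|/N)\,d\bar\mu(y)$ vanishes on $\Omega$ and is positive elsewhere. In our notation, the classical formula for the hook integral \cite{LS,VK} reads
\begin{equation}\label{eq:VK}
I(C):=\frac{N^2}2+\iint_{x<y}(1-\eta(x))\eta(y)\log\frac{y-x}N\,dx\,dy=Q+\int v\,\bar U.
\end{equation}
Since $v\ge0$ outside $\Omega$, we have $I(C)\ge Q$.

\begin{lemma}\label{lem:disc}
If $C$ is a profile, $a\in\{0,\frac12\}$, and $P(x)=C(x-a)$, then $E(P)=I(C)+O(L)$.
\end{lemma}
\begin{proof}
Let $X$ have law $\mu$, and let $Z=\lceil X+a-\theta\rceil$ with $\theta$ independent and uniform in $[0,1]$. Then $\eta(x)=\mathbb P(X>x)$ and $\eta_x=\mathbb P(Z>x)$. Let $(X',Z')$ be an independent copy, and put $W(d):=\frac{d^2}2(\log\frac{|d|}N-\frac32)$. We find that
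\[
I(C)=\tfrac12N^2+\tfrac12\E\, W(X-X'),\qquad E(P)=\tfrac12N^2+\tfrac12\E\,\widetilde W(|Z-Z'|),
\]
where $\widetilde W(d):=\frac d2k(0)+\sum_{r=1}^d(d-r)k(r)$. The asymptotic formula for $\prod_{j<d}j!$ gives $\widetilde W(d)=W(d)+O(\log(2+d))$. Given $X$ and $X'$, the variable $(Z-Z')-(X-X')$ is bounded and has mean zero. Since $W''(d)=\log(|d|/N)$, Taylor's formula with integral remainder finishes the proof.
\end{proof}

\subsection{The surface tension}

Let
\[
\phi(y):=\{y\}(1-\{y\})=\frac16-\sum_{j\ge1}\frac{\cos2\pi jy}{\pi^2j^2},\qquad \sigma(\rho):=\frac12\sum_{r\ge1}w(r)\phi(r\rho)\ge0.
\]
For $m\ge1$, the $m$-th Fourier coefficient of $\sigma''$ is
\begin{equation}\label{eq:sigmahat}
\sum_{r\mid m}r^2w(r)=d(m)+O(1),
\end{equation}
where $d(m)$ is the number of divisors. Hence $\sigma'\in L^2[0,1]$, and $\sigma$ has bounded variation. On $(0,1)$, the second derivative of $\phi(r\rho)$ is $-2r^2$ plus point masses $2r$ at the points $j/r$. Integrating by parts twice, we get
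\begin{equation}\label{eq:phiint}
\int_\Omega\phi(r\bar\eta)\,dx=2\pi N\int_0^1\phi(r\rho)\sin\pi\rho\,d\rho=N\Big(\frac{8r^2}{\pi^2}-\frac{4c_r}\pi\Big).
\end{equation}
Therefore the functional
\[
\F(C):=Q+\int_\Omega\sigma(\eta(x))\,dx
\]
satisfies $\F(\bar C)=\dd N$. We also record the Frullani integral
\begin{equation}\label{eq:laplace}
w(r)=\int_0^\infty e^{-zr}\,4\sinh^2(z/2)\,\frac{dz}z\qquad(r\ge2).
\end{equation}

\subsection{Quadratic variation}

For a function $g$ on an interval, let $V(g)^2$ be the supremum of $\sum_i|g(x_{i+1})-g(x_i)|^2$ over all increasing sequences. Then $V$ is a seminorm, and a monotone change of variable does not increase it. On $\R$ we have
\begin{equation}\label{eq:shift}
\|g(\cdot+h)-g\|_2^2\le|h|\,V(g)^2.
\end{equation}
For $z>0$, put $[g]_z^2:=z^2\iint_{x<y}e^{-z(y-x)}(g(x)-g(y))^2\,dx\,dy$. Then
\begin{equation}\label{eq:znorm}
[g]_z\le V(g),\qquad\int_0^\infty[g]_z^2\,\frac{dz}z=2Q(g).
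\end{equation}

\begin{lemma}\label{lem:var}
If $\chi:\Z\to\R$ decays exponentially, then on $0\le\rho\le1$,
\[
V\Big(\sum_i\chi(i)\saw{i\rho}\Big)\ll\sum_i(1+|i|)\log(2+|i|)\,|\chi(i)-\chi(i+1)|.
\]
\end{lemma}
\begin{proof}
By partial summation, it suffices to show that $V(S)\ll m\log2m$ for $S(\rho)=\sum_{i=1}^m\saw{i\rho}$. Since $(a-b)^2\le2\big|a|a|-b|b|\big|$, the number $V(S)^2$ is at most twice the total variation of $S|S|$. By periodicity, this total variation is twice the upward variation. The function $S$ has only downward jumps, and its slope between them is $m(m+1)/2$. Thus $V(S)^2\ll m^2\int_0^1|S|$.

Truncating the Fourier series of the sawtooth at frequency $m^2$ changes $S$ by $O(1)$ in $L^2$. The $L^1$ bound for the Dirichlet kernel then gives $\int_0^1|S|\ll\log^22m$.
\end{proof}

\section{Convexity of the minimizers}\label{sec:convex}

Let $P=P_\la$ satisfy $E(P)=E_{\min}$. Let $C$ be the largest convex function with $C\le P$ on $\Z$. It is a piecewise linear profile.

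\begin{proposition}\label{prop:convex}
We have $P=\lceil C\rceil$ on $\Z$.
\end{proposition}

To prove this, we compare $P$ with its translates. Write $\nu_r(x):=P(x)-P(x+r)$.

\begin{lemma}\label{lem:cross}
If $r\ge1$ and $x<y$, then $\nu_r(y)\le\nu_r(x)+1$.
\end{lemma}
\begin{proof}
Otherwise $\nu_r(x)<a<\nu_r(y)$ for an integer $0<a<r$. Put $P'=P(\cdot+r)+a$ and $D=P'-P=a-\nu_r$. Then $D$ changes by at most $1$ at each step. It is negative near $-\infty$ and positive near $+\infty$, and $D(x)>0>D(y)$. Group the points where $D\ne0$ into maximal blocks of constant sign, $I_0<I_1<\dots<I_{m+1}$. The signs alternate, $m\ge2$ is even, and different blocks are not adjacent.

For $1\le j\le m$, let $g=D\mathbf 1_{I_j}$. Both $P+g$ and $P'-g$ are integer height functions. Summation by parts gives $U_{P'}(x)-U_P(x)=\sum_yw(x-y)(D(x)-D(y))$. By Lemma~\ref{lem:quad},
\[
0\le E(P+g)+E(P'-g)-2E_{\min}=\sum_{x\in I_j,\ y\notin I_j}w(x-y)D(x)D(y).
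\]
For $|x-y|\ge2$, the weight $w(x-y)$ is the integral of $(x'-y')^{-2}$ over the unit intervals centered at $x$ and $y$. Let $\pi_i$ be the measure with density $|D(x)|$ on the unit interval centered at each $x\in I_i$. Choose independent random points $x_1<\dots<x_m$ with laws proportional to $\pi_1,\dots,\pi_m$. The last inequality becomes
\begin{equation}\label{eq:stable}
\sum_{i\ne j}(-1)^{i-j}\,\E\int\frac{d\pi_i(y)}{(x_j-y)^2}\ge0\qquad(1\le j\le m).
\end{equation}

Let $p(y)=\prod_{j=1}^m(y-x_j)$ and $\Delta=\prod_{i<j}(x_j-x_i)$. The variable $(-1)^j\Delta/p'(x_j)$ is positive and does not involve $x_j$. Multiplying \eqref{eq:stable} by its expectation and summing over $j$, we obtain
\begin{equation}\label{eq:contr}
\E\Big[\Delta\sum_{i=0}^{m+1}\int(-1)^iR_i\,d\pi_i\Big]\ge0,\qquad R_i(y):=\sum_{1\le j\le m,\ j\ne i}\frac1{p'(x_j)(x_j-y)^2}.
\end{equation}
For $i=0$ and $i=m+1$, partial fractions give $R_i=p'/p^2$. Hence $(-1)^iR_i<0$ on the support of $\pi_i$. For $1\le i\le m$, let $p_i(y)=p(y)/(y-x_i)$. Partial fractions now show that $-R_i(y)$ is the second divided difference of $1/p_i$ at $x_i,y,y$. On the convex hull of the support of $\pi_i$, the function $(-1)^i/p_i$ is positive and log-convex, and hence convex. So $(-1)^iR_i\le0$ there. This contradicts \eqref{eq:contr}.
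\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
Suppose that $P(c)\ge C(c)+1$. Let $a<c<b$ be the nearest integers with $P=C$, and put $c'=a+b-c$. The function $C$ is affine on $[a,b]$, and $P(c')>C(c')$. By integrality, $P(c)+P(c')\ge P(a)+P(b)+2$. With $r=c-a$, this says that $\nu_r(c')\ge\nu_r(a)+2$, contrary to Lemma~\ref{lem:cross}.
\end{proof}

\section{Asymptotics of the hook products}\label{sec:products}

\subsection{A lower bound}

We keep the functions $P$ and $C$ of Section~\ref{sec:convex}, and prove the following.

\begin{proposition}\label{prop:lower}
We have $E_{\min}\ge\F(C)-O\big(L^3+L^{11/6}\sqrt Q\big)$.
\end{proposition}

Put $s:=P-C$ on $\Z$. Call the zeros of $s$ \emph{vertices}, and the intervals between consecutive vertices \emph{edges}. The measure $\mu$ is supported on the vertices. By Proposition~\ref{prop:convex}, on an edge $F=[a,a+q]$ the slope $\eta$ is a fraction $p/q$ in lowest terms, and $s(a+i)=\{ip/q\}$. We write $q(x)$ for the length of the edge containing $x$. Lemmas~\ref{lem:quad} and~\ref{lem:disc} and \eqref{eq:VK} give
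\begin{equation}\label{eq:split}
E_{\min}\ge Q+\widetilde Q(s)+\sum_ys(y)\int k(x-y)\,d\mu(x)-O(L).
\end{equation}

For $z>0$, define
\[
M^\pm(x):=\sum_{i\ge1}e^{-zi}\{\pm i\eta(x)\}=\beta(x)\pm\Lambda(x),
\]
where
\[
\Lambda(x)=\sum_{i\ge1}e^{-zi}\saw{i\eta(x)},\qquad\beta(x)=\frac12\Big(\frac1{e^z-1}-\frac1{e^{zq(x)}-1}\Big).
\]
These functions are constant on edges and vanish for $|x|>3N^2$. Summing a geometric series, we find for an edge $F=[a,b]$ that
\begin{equation}\label{eq:edge}
\sum_{y\in F}e^{-z|x-y|}s(y)=z\int_Fe^{-z|x-y|}M^\pm(y)\,dy,
\end{equation}
with the sign $+$ if $x\le a$ and the sign $-$ if $x\ge b$. The sum of $q^{-2}$ over the distinct slopes $p/q$ is $O(L)$. This fact, Lemma~\ref{lem:var}, and the monotonicity of $\eta$ give
\begin{equation}\label{eq:Vbounds}
V(\beta)\ll L^{1/2}/z,\qquad V(\Lambda)\ll L/z\qquad(N^{-4}\le z\le1).
\end{equation}

\begin{lemma}\label{lem:Qs}
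We have $\widetilde Q(s)=\int_\R\sigma(\eta)\,dx+O(L^3)$.
\end{lemma}
\begin{proof}
Let $s_F$ be the periodic extension of $s$ from the edge $F$. Over one period, the sum of $(s_F(x+r)-s_F(x))^2$ is $q\phi(rp/q)$. Hence
\[
\widetilde Q(s)-\int\sigma(\eta)=-\sum_{r\ge1}w(r)\delta_r,\qquad\delta_r:=\sum_F\sum_{x\in F}s(x)\big(s(x+r)-s_F(x+r)\big).
\]
Here $\delta_1=0$, so we may insert \eqref{eq:laplace}. By \eqref{eq:edge}, $\sum_re^{-zr}\delta_r=\mathcal B(M^-,M^+)$, where
\[
\mathcal B(f,g):=z^2\iint_{x<y}e^{-z(y-x)}f(x)\big(g(y)-g(x)\big)\,dx\,dy.
\]
The range $z\le N^{-4}$ contributes $O(1)$, because $\delta_r\ll N^2$. So does the range $z\ge1$, where $M^-$ and the total variation of $M^+$ are $O(e^{-z})$.

In the remaining range, write $M^-=2\beta-M^+$. By \eqref{eq:znorm} and \eqref{eq:Vbounds},
\[
\mathcal B(M^+,M^+)=-\tfrac12[M^+]_z^2\ll L^2/z^2.
\]
Since $\mathcal B(1,M^+)=0$, we may drop the constant term of $\beta$, leaving a function that is $O(1/(zq(x)))$. Only pairs with $\eta(x)\ne\eta(y)$ contribute. For each value of $\eta(x)$, these pairs have total weight $z^2\iint e^{-z(y-x)}\le1$. The Cauchy--Schwarz inequality gives $\mathcal B(\beta,M^+)\ll z^{-1}L^{1/2}[M^+]_z\ll L^2/z^2$. Integrating against $4\sinh^2(z/2)\,dz/z$ over $[N^{-4},1]$ yields $O(L^3)$.
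\end{proof}

\begin{lemma}\label{lem:linear}
We have $\sum_ys(y)\int k(x-y)\,d\mu(x)\ge-O\big(L^2+L^{11/6}\sqrt Q\big)$.
\end{lemma}

For the proof, and again in Section~\ref{sec:var}, we need an inequality valid for every profile. Let $J(\alpha):=2\pi N\sin\pi\alpha$, so that $|dx|=J(\alpha)\,|d\alpha|$ when $\alpha=\bar\eta(x)$. Put $u:=\eta-\bar\eta=-v'$.

\begin{lemma}\label{lem:cubic}
Every profile satisfies $\int_\Omega J(\bar\eta)|u|^3\,dx\le64Q$.
\end{lemma}
\begin{proof}
Fix $x\in\Omega$ and put $\alpha=\bar\eta(x)$. Consider the $y\in\Omega$ for which $\bar\eta(y)$ lies between $\alpha$ and $\alpha+u(x)/2$. Since $J$ is concave and nonnegative on $[0,1]$, they fill an interval of length at least $J(\alpha)|u(x)|/4$. By the monotonicity of $\eta$, between $x$ and such a $y$ the function $u$ has constant sign and $|u|\ge|u(x)|/2$. Thus $|v(x)-v(y)|\ge|u(x)||x-y|/2$. Now integrate.
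\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
\emph{Step 1: the edges.} For an edge $F$, put $F'=F\cap\Omega$ and $\omega_F=|F'|\,\bar\mu(F)$. On $F'$ the function $\eta$ is constant, while $\bar\eta$ runs over an interval of length $\bar\mu(F)$. On the middle half of that interval, $J$ is at least a quarter of its maximum over the interval. Hence $\int_{F'}J(\bar\eta)|u|^3dx\gg\omega_F^2$, and Lemma~\ref{lem:cubic} gives
\begin{equation}\label{eq:omega}
\sum_F\omega_F^2\ll Q.
\end{equation}
We also have
\begin{equation}\label{eq:dist}
\dist(x,\partial F)\ll|F'|\qquad(x\in F').
\end{equation}
This is clear if $F=[a,b]$ has an endpoint in $\Omega$. If $F\supset\Omega$, then $|a|b/2\le|\la|\le eN^2$, so one endpoint is $O(N)$.

\emph{Step 2: smoothing.} With $\gamma$ denoting Euler's constant, let
\[
k^*(d):=\int_0^1(1-e^{-z|d|})\frac{dz}z-\gamma-\log N=\log\frac{|d|}N+\int_1^\infty e^{-z|d|}\frac{dz}z,
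\]
and put $T(x)=\sum_ys(y)k^*(x-y)$. As $s$ vanishes on the support of $\mu$, the sum in the lemma is $\int T\,d\mu+O(1)$. Moreover, $\int T\,d\bar\mu\ge\sum_ys(y)\bar U(y)\ge0$. It therefore suffices to bound
\[
\int T\,d(\bar\mu-\mu)=\int_0^1\frac{dz}z\int A_z\,d(\mu-\bar\mu),\qquad A_z(x):=\sum_ys(y)e^{-z|x-y|}.
\]
Since $A_z$ is $O(zN^2)$-Lipschitz, the range $z\le N^{-4}$ contributes $O(1)$. From now on $N^{-4}\le z\le1$, a range of measure $4L$ with respect to $dz/z$.

We replace $A_z$ by
\[
B_z(x):=z\int e^{-z|x-y|}\big(\beta(y)+\sgn(y-x)\Lambda(y)\big)\,dy.
\]
By \eqref{eq:edge}, an edge $F$ contributes equally to $A_z$ and $B_z$ outside its interior. Hence $A_z-B_z$ vanishes at the vertices, and
\[
\int_F(A_z-B_z)\,dx=\frac{q-1}z-2q\,\beta|_F=O(q).
\]
Also, $A_z-B_z$ is $O(1)$-Lipschitz. Let $e_F=\min(1,q/\dist(F,\partial\Omega))$. If $F\subset\Omega$ and $e_F<1$, the density of $\bar\mu$ varies on $F$ by a factor $1+O(e_F)$. Using \eqref{eq:dist} for the other edges, we obtain in all cases
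\[
\int_F(A_z-B_z)\,d\bar\mu\ll\bar\mu(F)+e_F\,\omega_F.
\]
Since $e_F\ll\int_F(1+\dist(x,\partial\Omega))^{-1}dx$, the sum of $e_F^2$ over the edges meeting $\Omega$ is $O(L)$. By \eqref{eq:omega}, the replacement costs $O(L+L^{3/2}\sqrt Q)$ in total.

Let $v_z:=v-v*\frac z2e^{-z|\cdot|}$. Then
\[
v_z''=v''+z^2v_z,\qquad|v_z'|\le2,\qquad Q(v_z)\le Q,\qquad z\|v_z\|_2^2\le[v]_z^2.
\]
Since $\mu-\bar\mu=v''$, integration by parts gives
\[
\int B_z\,d(\mu-\bar\mu)=-2z^2\int\beta v_z+2\int g\,v_z',\qquad g:=z\Lambda.
\]
The first term is at most $z[\beta]_z[v]_z$ in absolute value. By \eqref{eq:znorm} and \eqref{eq:Vbounds}, it contributes $O(L\sqrt Q)$.

\emph{Step 3: splitting $g$.} Put $\ell=L^{-2/3}/z$. Let $Y$ be an integer random variable with $\mathbb P(Y=i)$ proportional to $(\sin y/y)^4$ at $y=\pi i/(2\ell)$. Then $\E Y^2\ll\ell^2$. By Poisson summation, $Y$ is uniform modulo every $q\le\ell$. With $\chi(i)=\frac z2\sgn(i)e^{-z|i|}$, we have $g=\sum_i\chi(i)\saw{i\eta}$. Write
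\[
g=g_1+g_2,\qquad g_2:=\E\sum_i\chi(i-Y)\saw{i\eta}.
\]
Then $|g_2|\ll1$, and $g_2$ vanishes on every edge of length at most $\ell$.

Apply Lemma~\ref{lem:var} to $\chi-\chi(\cdot-y)$. For $|i|\le2|y|+1$, use that $\chi$ has total variation $O(z)$. For the other $i$, the differences are $O(z^3|y|e^{-z|i|/2})$. The resulting bound is $O(z|y|\log(N+|y|))$. Taking expectations gives
\[
V(g_1)\ll z\ell L=L^{1/3},\qquad V(g_2)\ll L.
\]

Let $\tilde g_1$ be the moving average of $g_1$ over intervals of length $N^{-2}$. The support of $g_1$ has length $O(N^2)$. So \eqref{eq:shift} gives $\|g_1-\tilde g_1\|_1\ll V(g_1)$ and
\[
\|\tilde g_1(\cdot+h)-\tilde g_1\|_2^2\ll V(g_1)^2\min(N^2h^2,|h|,N^2).
\]
Hence $Q(\tilde g_1)\ll LV(g_1)^2$. By \eqref{eq:dual}, $\int g_1v_z'\ll L^{1/3}(1+\sqrt{LQ})$, which contributes $O(L^{4/3}+L^{11/6}\sqrt Q)$.

\emph{Step 4: the long edges.} We have $\int g_2v_z'=-\sum_aj_av_z(a)$, where $j_a$ is the jump of $g_2$ at the vertex $a$. Here $j_a\ll1$ and $\sum_aj_a^2\ll L^2$. If $j_a\ne0$, then $a$ is an endpoint of an edge $F$ longer than $\ell$, say the left one. For $0\le h\le\ell/2$, the identity $v_z''=-\bar\mu+z^2v_z$ inside $F$ and \eqref{eq:dist} give
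\[
v_z(a)-2v_z(a+h)+v_z(a+2h)\ll\omega_{F,\ell}+\ell z^2\int_a^{a+\ell}|v_z|,\qquad\omega_{F,\ell}:=\min(\ell,|F'|)\,\bar\mu(F).
\]
Averaging over $h$, we get $|v_z(a)|\ll\omega_{F,\ell}+(\ell^{-1}\int_Fv_z^2)^{1/2}$. At most two edges contain a point of $\partial\Omega$ in their interior, and for these we use $j_a\omega_{F,\ell}\ll\sqrt Q$. By the Cauchy--Schwarz inequality,
\[
\int g_2v_z'\ll\sqrt Q+L\Big(L^{2/3}[v]_z^2+\sum_{F\subset\Omega,\ |F|>\ell}\ell^2\bar\mu(F)^2\Big)^{1/2}.
\]
By \eqref{eq:znorm} and \eqref{eq:omega}, the integral of the expression in parentheses against $dz/z$ is $O(L^{2/3}Q)$. So $g_2$ contributes $O(L\cdot L^{1/2}\cdot L^{1/3}\sqrt Q)$, as required.
\end{proof}

Since $\sigma\ge0$, Proposition~\ref{prop:lower} follows from \eqref{eq:split} and Lemmas~\ref{lem:Qs} and~\ref{lem:linear}.

\subsection{An upper bound from doubled distinct partitions}

Now let $C$ be any profile for which $v$ is even and supported in $\Omega$. Then $C(-x)=C(x)+x$. Define
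\begin{equation}\label{eq:round}
P^*(x):=C(x-\tfrac12)-\tfrac12\mathbf 1_{x\le0},\qquad P_\theta:=\lfloor P^*+\theta\rfloor\quad(0\le\theta<1).
\end{equation}
By \eqref{eq:DD}, each $P_\theta$ is the height function of a doubled distinct partition.

\begin{proposition}\label{prop:upper}
We have $\int_0^1E(P_\theta)\,d\theta=\F(C)+O(L^2)$.
\end{proposition}
\begin{proof}
The increments $\eta_x$ of $P^*$ are those of $C(\cdot-\frac12)$, except that $\eta_0$ is $0$ instead of $\frac12$. Since $\eta_{-x}=1-\eta_x$ for $x\ne0$, the double sum in the definition of $E$ does not depend on $\eta_0$. Lemma~\ref{lem:disc} and \eqref{eq:VK} thus give $E(P^*)=Q+O(L)$. Averaging Lemma~\ref{lem:quad} over $\theta$, we obtain
\[
\int_0^1E(P_\theta)\,d\theta=E(P^*)+\frac12\sum_{r\ge1}w(r)\sum_x\phi(\eta_x+\dots+\eta_{x+r-1}).
\]
As $\sigma$ has bounded variation, $\sum_x\sigma(\eta_x)=\int_\Omega\sigma(\eta)+O(1)$. By the Fourier series of $\phi$, it remains to show that $\sum_{j\ge1}j^{-2}|\sum_rw(r)\delta_{j,r}|\ll L^2$, where
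\[
\delta_{j,r}:=\sum_x\big(e(j(\eta_x+\dots+\eta_{x+r-1}))-e(jr\eta_x)\big).
\]
We have $\delta_{j,1}=0$. Also $\delta_{j,r}\ll N$, since $P^*$ is an integer at all but $O(N)$ points. So we may assume that $j\le N$, insert \eqref{eq:laplace}, and assume that $z\ge1/N$.

Put $\zeta_x=e^{-z}e(j\eta_x)$, $a_x=\sum_{r\ge1}\zeta_x\cdots\zeta_{x+r-1}$, and $b_x=\zeta_x/(1-\zeta_x)$. The relation $a_x=\zeta_x(1+a_{x+1})$ gives
\[
\sum_re^{-zr}\delta_{j,r}=\sum_x(a_x-b_x)=\sum_xb_x(a_{x+1}-a_x).
\]
Both $|a_x|$ and $|b_x|$ are at most $1/(e^z-1)$. The sequence $\eta_x$ is monotone apart from one term, so $b_x$ has total variation $O(j/(e^z-1))$. By partial summation, the last sum is $O(j/(e^z-1)^2)$. Hence $\sum_rw(r)\delta_{j,r}\ll1+j\int_{1/N}^\infty e^{-z}\,dz/z\ll jL$, which suffices.
\end{proof}

\section{Asymptotics of the variational problem}\label{sec:var}

Put $\Gamma:=L^4/(96\pi^4)$. In this section we minimize $\F$.

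\begin{proposition}\label{prop:var}
\begin{enumerate}
\item Every profile satisfies
\[
\F(C)\ge\dd N+Q-2\sqrt{\Gamma Q}-O\big(L^2+L^{5/3}\sqrt Q+Q^{2/3}\big).
\]
\item There is a profile with $\F(C)\le\dd N-\Gamma+O(L^{11/3})$ for which $v$ is even and supported in $\Omega$, and uniformly $v=o(1)$ and $C''=(1+o(1))\bar C''$.
\end{enumerate}
\end{proposition}

For a smooth $1$-periodic function $\tau$, let
\[
\|\tau\|_*^2:=\int_0^1\tau'\,|D|\tau'=\sum_{m\ne0}\frac{|\widehat{\tau''}(m)|^2}{2\pi|m|}.
\]
Given a profile, write
\[
\mathcal D(\tau):=\int_\Omega\big(\tau(\eta)-\tau(\bar\eta)\big)dx=\int_\Omega\tau'(\bar\eta)\,u\,dx+\mathcal R(\tau).
\]

\begin{lemma}\label{lem:crude}
If $\tau$ is even, then $|\int_\Omega\tau'(\bar\eta)u\,dx|\le\|\tau\|_*\sqrt{2Q/\pi}$ and $\mathcal D(\tau)\ll\|\tau\|_*\sqrt Q$.
\end{lemma}
\begin{proof}
Write $\tau'(\rho)=\sum_{m\ge1}a_m\sin2\pi m\rho$. The function $A=\tau'(\bar\eta)$ vanishes outside $\Omega$. Under the map $x=N(\zeta+\zeta^{-1})$ from a half disc to a half plane, its harmonic extension is $\sum a_m\operatorname{Im}\zeta^{2m}$. By the conformal invariance of the Dirichlet integral, $\int A|D|A=\pi\sum ma_m^2=\|\tau\|_*^2$. The first bound now follows from \eqref{eq:dual}.

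In the variable $\alpha=\bar\eta(x)$, we have $\mathcal R(\tau)=\int_0^1J(\alpha)\int_\alpha^{\alpha+u}(\tau'(\rho)-\tau'(\alpha))\,d\rho\,d\alpha$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:cubic},
\[
\mathcal R(\tau)^2\le\iint_{[0,1]^2}\Big(\frac{\tau'(\rho)-\tau'(\alpha)}{\rho-\alpha}\Big)^2d\rho\,d\alpha\cdot\int_0^1J^2|u|^3d\alpha\ll\|\tau\|_*^2\,Q.\qedhere
\]
\end{proof}

\subsection{The surface tension near rational slopes}

Fix an even smooth function $b$ supported in $[-1,1]$ with $\int b=1$. Let $B$ be the even function supported in $[-1,1]$ with $B''(y)=2b(2y)-b(y)$. Below, $\delta$ runs over $1,\frac12,\frac14,\dots$. For a reduced fraction $p/q$ modulo $1$ and $\delta\le q^{-2}$, the \emph{atom} $B_{p/q,\delta}$ is the periodization of $\delta B((\rho-p/q)/\delta)$.

The centers of the atoms of scale $\delta$ are $\delta$-separated. So if $\tau_\delta$ is a combination of them whose coefficients have $\ell^2$ norm $A_\delta$, then $\|\tau_\delta'\|_2\ll\delta^{1/2}A_\delta$ and $\|\tau_\delta''\|_2\ll\delta^{-1/2}A_\delta$. Consequently,
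\begin{equation}\label{eq:orth}
\langle\tau_\delta,\tau_{\delta'}\rangle_*\ll(\delta/\delta')^{1/2}A_\delta A_{\delta'},\qquad\Big\|\sum_\delta\tau_\delta\Big\|_*^2\ll\sum_\delta A_\delta^2.
\end{equation}
The same holds with any fixed smooth compactly supported function in place of $B$.

We compare $\sigma$ with
\[
\sigma_1:=\sum_{r\ge1}\frac2r\sum_{a\bmod r}\ \sum_{\delta\le r^{-2}}B_{a/r,\delta}=\sum_{p/q}\ \sum_{\delta\le q^{-2}}c(q,\delta)B_{p/q,\delta},\qquad c(q,\delta)=\frac1q\Big(\log\frac1{q^2\delta}+O(1)\Big).
\]
Put $K:=L^{10}$. Call an atom \emph{main} if
\[
q\ge K,\qquad\|p/q\|\ge2/K,\qquad K(qN)^{-1/2}\le\delta\le(Kq)^{-2}.
\]
From now on, $\tau$ denotes the part of $\sigma_1$ formed by the main atoms. It is even, and it is supported in $\|\rho\|\ge3/(2K)$. The main atoms have $O(L)$ scales, and their coefficients satisfy
\begin{equation}\label{eq:main}
\delta\le K^{-4},\qquad c\ll L/K,\qquad c\,\delta^{-2}\ll LN/K^2,\qquad\sum c^2\ll L^4.
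\end{equation}

\begin{lemma}\label{lem:reduce}
Every profile satisfies
\[
\F(C)=\dd N+Q+\int_\Omega\tau'(\bar\eta)u\,dx+O\big(L^2+L^{5/3}\sqrt Q+Q^{2/3}\big).
\]
\end{lemma}
\begin{proof}
We have $\F(C)=\dd N+Q+\mathcal D(\sigma)$. The $m$-th Fourier coefficient of $\sigma_1''$ is $\sum_{rj=m}2(1-\widehat b(m\delta_r))$, where $\delta_r$ is the largest scale not exceeding $r^{-2}$. Compare this with \eqref{eq:sigmahat}, using $d(m)=\sum_{rj=m}(1+\sgn(j-r))$. The $m$-th coefficient of $(\sigma-\sigma_1)''$ is then $O(1+\epsilon_m)$, where $\epsilon_m=\sum_{rj=m}\min(r/j,j/r)$. Every solution of $rj=r'j'$ has the form $(r,j,r',j')=(x_1y_1,x_2y_2,x_1y_2,x_2y_1)$. Hence
\[
\sum_{m\le N}\frac{\epsilon_m^2}m\le\Big(\sum_{x_1,x_2\le N}\frac{\min(x_1/x_2,x_2/x_1)}{x_1x_2}\Big)^2\ll L^2.
\]
Thus $\sigma-\sigma_1$ is an even trigonometric polynomial with $\|\cdot\|_*\ll L$, plus a tail that is uniformly $O(L/N)$. By Lemma~\ref{lem:crude}, $\mathcal D(\sigma-\sigma_1)\ll L+L\sqrt Q$.

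Next consider the atoms with $\delta<(qN)^{-1/2}$. Those with $q>N^{1/3}$ have $\delta\le N^{-2/3}$, and their sum is uniformly $O(1/N)$. For each $p/q$ with $q\le N^{1/3}$, their sum is $O(Lq^{-1}(qN)^{-1/2})$ and is supported within $(qN)^{-1/2}$ of $p/q$. Majorize its absolute value by a smooth bump of comparable height and width, and let $\tau_2$ be the sum of these bumps. Then $\int_0^1\tau_2\ll L^2/N$, and $\|\tau_2\|_*^2\ll L^3$ by \eqref{eq:orth}. So these atoms contribute to $\mathcal D(\sigma_1)$ at most
\[
O(1)+|\mathcal D(\tau_2)|+2\int_\Omega\tau_2(\bar\eta)\,dx\ll L^2+L^{3/2}\sqrt Q.
\]

The remaining atoms that are not main have $q\le N^{1/3}$. Each has $q<K$, or $\|p/q\|<2/K$, or one of $O(\log K)$ scales depending on $q$. For them $\sum c^2\ll L^3\log L$. By \eqref{eq:orth} and Lemma~\ref{lem:crude}, they contribute $O(L^{5/3}\sqrt Q)$.

It remains to bound $\mathcal R(\tau)$. By \eqref{eq:main}, $\|\tau''\|_3^3\ll L^2\sum c^3\delta^{-2}\ll L^7N/K^2$. Let $M$ be the uncentered Hardy--Littlewood maximal function of $\tau''$ on $[0,1]$. The integrand of $\mathcal R(\tau)$ is at most $u^2M(\bar\eta)$ in absolute value, and the $x$ with $\|\bar\eta(x)\|\le1/N$ contribute $O(1)$. By H\"older's inequality and Lemma~\ref{lem:cubic},
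\[
\mathcal R(\tau)\ll1+Q^{2/3}\Big(\int_{\|\alpha\|\ge1/N}\frac{M(\alpha)^3}{J(\alpha)}\,d\alpha\Big)^{1/3}.
\]
Where $\|\alpha\|\ge1/K$, we use $J\gg N/K$ and the maximal inequality in $L^3$. Elsewhere $M^3\ll K\|\tau''\|_3^3$, in view of the support of $\tau$. The integral is therefore $O(KL\|\tau''\|_3^3/N)=O(1)$.
\end{proof}

\begin{lemma}\label{lem:norm}
We have $\|\tau\|_*^2=\dfrac{L^4}{48\pi^3}+O(L^3\log L)=2\pi\Gamma+O(L^3\log L)$.
\end{lemma}
\begin{proof}
We first discard pairs of atoms with distinct centers. Pairs whose scales differ by a factor of more than $K$ contribute $O(K^{-1/2}L^4)$. To see this, apply \eqref{eq:orth} to all atoms and then to each center separately. For the other pairs, the distance $d$ between the centers satisfies
\[
d\ge\frac1{qq'}\ge K^2\sqrt{\delta\delta'}\ge K\max(\delta,\delta').
\]
The kernel of $|D|$ is $O(d^{-2})$, so their inner product is $O(\delta\delta'/d^2)$. By the separation of the centers and Schur's test, these pairs contribute $O(L^5/K)$.

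Let $\tau_{p/q}$ be the part of $\tau$ centered at $p/q$, and let its scales run from $\delta_1$ to $\delta_2$. Up to a factor of modulus one, the $m$-th Fourier coefficient of $q\tau_{p/q}''$ is
\[
\sum_{\delta_1\le\delta\le\delta_2}q\,c(q,\delta)\big(\widehat b(m\delta/2)-\widehat b(m\delta)\big).
\]
The differences are $O(\min(m\delta,1/(m\delta)))$, and their sum over all powers of $2$ is $1$. So the coefficient is
\[
\log(m/q^2)+O\big(1+Lm\delta_1+L/(m\delta_2)\big)\qquad\text{for }1/\delta_2\le m\le1/\delta_1,
\]
and it is $O(L\min(m\delta_2,1/(m\delta_1)))$ for the other $m\ge1$. For $K\le q\le N^{1/3}$ and $\|p/q\|\ge2/K$, it follows that
\[
\pi q^2\|\tau_{p/q}\|_*^2=\int_{q^2}^{\sqrt{qN}}\log^2\Big(\frac m{q^2}\Big)\frac{dm}m+O(L^2\log L)=\frac1{24}\log^3\frac N{q^3}+O(L^2\log L).
\]
The excluded fractions affect the total by $O(L^3\log L)$. Finally, Euler's function satisfies
\[
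\sum_{q\le N^{1/3}}\frac{\varphi(q)}{q^2}\log^3\frac N{q^3}=\frac6{\pi^2}\cdot\frac{L^4}{12}+O(L^3).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:var}}

Part (1) follows from Lemmas~\ref{lem:crude}, \ref{lem:reduce}, and~\ref{lem:norm}.

For part (2), let $G_0=-\frac1\pi|D|\tau$. For $j\le2$, the $j$-th derivative of $|D|B_{p/q,\delta}$ is
\[
O\big(\delta^{-j}(1+\|\rho-p/q\|/\delta)^{-2}\big).
\]
Also $\pi\|G_0\|_2=\|\tau'\|_2$. Hence \eqref{eq:main} gives
\begin{equation}\label{eq:G}
G_0\ll\frac{L^2}K,\qquad G_0'\ll\frac{L^2N}{K^6},\qquad G_0''\ll\frac{L^2N}{K^2},\qquad\|G_0\|_2\ll\frac{L^2}{K^2}.
\end{equation}
For $\|\rho\|\le1/K$, we have $G_0^{(j)}\ll K^{1+j}\|\tau\|_\infty\ll LK^{j-4}$. Multiply $G_0$ by a smooth even cutoff that vanishes for $\|\rho\|\le1/(2K)$ and equals $1$ for $\|\rho\|\ge1/K$. The resulting function $G$ differs from $G_0$ by $O(L/K^2)$ in the $C^2$ norm, and it still satisfies \eqref{eq:G}.

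Set $v=G(\bar\eta)$ and $C=\bar C+v$. Then $v$ is even, supported in $\Omega$, and $o(1)$. We have $\eta=\Psi(\bar\eta)$, where $\Psi(\rho)=\rho+G'(\rho)/J(\rho)$. By \eqref{eq:G}, $\Psi'=1+O(L^2/K)$. So $C$ is a profile with $C''=(1+o(1))\bar C''$. Changing variables, we get
\[
\int_\Omega\tau'(\bar\eta)u\,dx=\int_0^1\tau'G'\,d\rho=-\frac1\pi\|\tau\|_*^2+O(1).
\]
In the variables $\alpha=\bar\eta(x)$ and $\rho=\bar\eta(y)$, the kernel of $Q$ on $\Omega\times\Omega$ becomes
\[
\frac{\pi^2}{4\sin^2(\pi(\alpha-\rho)/2)}-\frac{\pi^2}{4\sin^2(\pi(\alpha+\rho)/2)}.
\]
If $\alpha$ or $\rho$ lies in the support of $G$, this differs from the periodic kernel $\pi^2/\sin^2\pi(\alpha-\rho)$ by $O(K^2)$. Pairs with a point outside $\Omega$ contribute $O(K\|G\|_2^2)$. Thus
\[
Q=\frac\pi2\int_0^1G\,|D|G+O(K^2\|G\|_2^2)=\frac1{2\pi}\|\tau\|_*^2+O(1).
\]
Lemmas~\ref{lem:reduce} and~\ref{lem:norm} now give $\F(C)=\dd N-\Gamma+O(L^{11/3})$. \qed

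\section{Proof of Theorems~\ref{thm:main}, \ref{thm:spin}, and~\ref{thm:hooks}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

Note that $\Gamma=(\log n)^4/(1536\pi^4)$. Propositions~\ref{prop:lower} and~\ref{prop:var}(1) give
\[
E_{\min}\ge\dd N-\Gamma+(\sqrt Q-\sqrt\Gamma)^2-O\big(L^3+L^{11/6}\sqrt Q+Q^{2/3}\big).
\]
Whatever the value of $Q$, this implies that
\begin{equation}\label{eq:Emin}
E_{\min}\ge\dd N-\Gamma-O(L^{23/6}).
\end{equation}
By \eqref{eq:fE}, we obtain the required upper bound for $d_n$.

The branching rule gives $d_{n+1}\ge d_n$. So it remains to find, for even $n$, a doubled distinct partition of size exactly $n$ with energy at most $\dd N-\Gamma+O(L^{23/6})$. Apply \eqref{eq:round} to the profile of Proposition~\ref{prop:var}(2). Proposition~\ref{prop:upper} and \eqref{eq:Emin} show that
\[
E_{\min}=\dd N-\Gamma+O(L^{23/6}),\qquad\int_0^1\big(E(P_\theta)-E_{\min}\big)d\theta\ll L^{23/6}.
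\]
The integrand is nonnegative. Hence it is $O(L^{23/6})$ at some $\theta_1\in[0.40,0.41]$ and at some $\theta_2\in[0.59,0.60]$.

For fixed $\epsilon>0$, we have $C''\asymp1/N$ on $[0,(2-\epsilon)N]$. By van der Corput's second derivative test \cite[Theorem 2.2]{GK}, the values $P^*(x)$ are asymptotically equidistributed modulo $1$ on subintervals of $[0,2N]$ of length $\gg N$. The size of $P_{\theta_1}$ is therefore
\[
2\sum_{x\ge1}P_{\theta_1}(x)=n-4N(\tfrac12-\theta_1)+o(N).
\]
It falls short of $n$ by an even number between $0$ and $0.41N$.

The function $D=P_{\theta_2}-P_{\theta_1}$ takes the values $0$ and $1$, and $D(1-x)=D(x)$. Let $D'$ be its restriction to $[1-y,y]$, and put $D''=D-D'$. As the integer $y$ increases from $0$ to $1.2N$, the sum $\sum_xD'(x)$ increases in steps of $0$ or $2$, from $0$ to at least $0.43N$. We choose $y$ so that this sum equals the shortfall.

For $1\le x\le1.2N$, the increments of $P^*$ lie in $[0.29,0.5]$. Since $\theta_2-\theta_1\le0.2$, we have $D(y)D(y+1)=0$. Hence $P_{\theta_1}+D'$ and $P_{\theta_1}+D''$ are both integer height functions, and the first belongs to a doubled distinct partition of $n$. By Lemma~\ref{lem:quad},
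\[
E(P_{\theta_1}+D')+E(P_{\theta_1}+D'')=E(P_{\theta_1})+E(P_{\theta_2})+\sum_{x,x'}w(x-x')D'(x)D''(x').
\]
The last sum is $O(L)$, and $E(P_{\theta_1}+D'')\ge E_{\min}$. Thus $E(P_{\theta_1}+D')\le E_{\min}+O(L^{23/6})$. \qed

\subsection{Proof of Theorem~\ref{thm:spin}}

For a strict partition $\la$ of $n$ with $\ell$ parts, \cite[Proposition 3.2]{CKKY} states that
\begin{equation}\label{eq:CKKY}
n_t(\lala)=2s_t(\la)+\mathbf 1_{t/2\in\la}-\mathbf 1_{t\in\la}.
\end{equation}
Hence $H(\lala)=2^\ell\prod_tt^{2s_t(\la)}$, and $(\widehat f^{\,\la})^2\asymp2^nn!^2/H(\lala)$. By Stirling's formula,
\begin{equation}\label{eq:spin}
2\log\frac{\widehat f^{\,\la}}{\sqrt{n!}}=\log\frac{f^{\lala}}{\sqrt{(2n)!}}+O(\log n).
\end{equation}
Now apply the second assertion of Theorem~\ref{thm:main} with $2n$ in place of $n$. \qed

\subsection{Proof of Theorem~\ref{thm:hooks}}

By \eqref{eq:CKKY}, \eqref{eq:spin}, and the first two theorems, part (2) follows from part (1). In part (1), the function $P=P_\la$ satisfies $E(P)=E_{\min}+o(N)$.

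Apply \eqref{eq:round} to $\bar C$, so that $\int_0^1E(P_\theta)\,d\theta=E_{\min}+o(N)$. Let $P^+$ and $P^-$ be the ceiling and the floor of $(P+P_\theta)/2$. Both are integer height functions. Expanding about their mean by Lemma~\ref{lem:quad}, we find that
\[
\widetilde Q(P-P_\theta)-\widetilde Q(P^+-P^-)=2\big(E(P)+E(P_\theta)-E(P^+)-E(P^-)\big).
\]
The average of the right side over $\theta$ is at most $o(N)$. On the left, $P^+-P^-$ is the parity of $P-P_\theta$. So every pair $(x,x+r)$ makes a nonnegative contribution. It contributes at least $2w(r)$ if $\nu_r(x)=P(x)-P(x+r)$ differs from $P_\theta(x)-P_\theta(x+r)$ by $2$ or more.

Fix $r$. For all but $O(r)$ points $x$, the number $P_\theta(x)-P_\theta(x+r)$ is an unbiased random rounding of $r\bar\eta(x)+o(1)$. Since $\bar\eta$ is strictly decreasing on $\Omega$, we conclude that
\begin{equation}\label{eq:balanced}
\nu_r(x)\in\big\{\lfloor r\bar\eta(x)\rfloor,\ \lfloor r\bar\eta(x)\rfloor+1\big\}\qquad\text{for all but $o(N)$ integers }x\in\Omega.
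\end{equation}
Summing \eqref{eq:balanced} over intervals and letting $r$ grow shows that $P-\bar C$ is constant on $\Omega$ up to $o(N)$. Outside $\Omega$ we have $P\ge\bar C$, and $\sum_x(P-\bar C)(x)=O(1)$. So the constant is $o(N)$. In particular, $\nu_r(x)(r-\nu_r(x))$ is nonzero at only $o(N)$ points outside $\Omega$.

The function $y(r-y)-\phi(y)$ is affine between consecutive integers and equals $y(r-y)$ at the integers. Using \eqref{eq:balanced}, the estimate $P=\bar C+o(N)$, and \eqref{eq:phiint}, we obtain
\[
\sum_x\nu_r(x)\big(r-\nu_r(x)\big)=\int_\Omega\big(r^2\phi(\bar\eta)-\phi(r\bar\eta)\big)dx+o(N)=\frac4\pi c_rN+o(N).
\]
On the other hand, there are exactly $2n_t(\la)+t$ integers $x$ with $\eta_x\ne\eta_{x+t}$. Hence the left side equals $\sum_{1\le t<r}(r-t)(2n_t(\la)+t)$. Taking second differences in $r$ gives $n_t(\la)=\gamma_tN+o(N)$. \qed

\end{document}
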